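# Abelian extensions of function fields and tropical curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the points that an abelian variety acquires over the maximal abelian extension $K^{\mathrm{ab}}$ of a function field $K$. Using tropical curves in tori with irrational periods, we construct non-zero abelian varieties with only finitely many $K^{\mathrm{ab}}$-points when $K$ is $\mathbb C(t)$, $\mathbb Q(x,y,z)$, or any finitely generated field of Kronecker dimension at least four. Over these fields the question of Frey and Jarden therefore has a negative answer, and $K^{\mathrm{ab}}$ is not large. The same method shows that a generic curve of genus at least three is not dominated by an abelian cover of the line, which is the case of unnested radicals in a conjecture of Zariski.

## 1. Introduction

### 1.1 Finiteness theorems

The growth of a Mordell–Weil group in an infinite field extension is poorly understood, even when the extension is abelian. Frey and Jarden [FJ] showed that an elliptic curve over $\mathbb Q$ has infinite rank over $\mathbb Q^{\mathrm{ab}}$, and asked whether every non-zero abelian variety does. The question makes equal sense over any Hilbertian field $K$, such as a function field or an infinite finitely generated field.

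The results known to us are all positive. Rosen and Wong [RW] treated Jacobians of cyclic covers of the line, Petersen [Pe] treated abelian covers over Hilbertian fields, and Im and Larsen [IL] obtained further cases.

A related problem comes from field arithmetic. A field is *large*, or *ample*, if every smooth curve over it with one rational point has infinitely many [Po]. Over a large field of characteristic zero, every non-zero abelian variety has infinite rank [FP]. So if $K^{\mathrm{ab}}$ were large, the Frey–Jarden question would have a positive answer over $K$. Whether $\mathbb Q^{\mathrm{ab}}$ is large is a well-known open problem; see [BF].

We answer both questions negatively over function fields with sufficiently many constants. The *Kronecker dimension* of a field is its transcendence degree over the prime field, increased by one in characteristic zero.

**Theorem 1.1** (= Theorem 5.2). *Let $k$ be a field of Kronecker dimension at least $3$, and let $d\ge1$. There is a non-zero abelian variety $\mathcal A$ over $k(t)$ such that $\mathcal A(L^{\mathrm{ab}})$ is finite for every extension $L/k(t)$ of degree at most $d$.*

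**Corollary 1.2** (= Corollary 5.3). *Let $K$ be a finitely generated transcendental extension of a field of Kronecker dimension at least $3$. Then some non-zero abelian variety over $K$ has only finitely many $K^{\mathrm{ab}}$-points, and $K^{\mathrm{ab}}$ is not large.*

This covers $\mathbb C(t)$, $\mathbb R(t)$, $\mathbb Q_p(t)$, and all finitely generated fields of Kronecker dimension at least $4$, such as $\mathbb Q(x,y,z)$ and $\mathbb F_p(w,x,y,z)$. We know of no earlier counterexample over any Hilbertian field.

These results come from a non-existence theorem for curves. Call a curve *$d$-abelian* if it is an abelian Galois cover of a curve of gonality at most $d$. The $1$-abelian curves are the abelian covers of $\mathbb P^1$.

**Theorem 1.3** (= Corollaries 4.3–4.5). *Let $d\geq1$. In any characteristic, every morphism from a $d$-abelian curve to $A$ is constant if*

1. *$A$ is a generic principally polarized abelian variety of dimension $g>2d$; or*
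2. *$A$ is the Jacobian of a generic curve of genus $g$, where either $d=1$ and $g\ge3$, or $g$ is sufficiently large in terms of $d$.*

*Moreover, over every algebraically closed field of Kronecker dimension at least $3$ there is an abelian variety of dimension $14d+1$ with this property.*

The closest earlier result is Pirola's theorem [Pi] that a generic complex abelian variety of dimension at least three receives no non-constant map from a hyperelliptic curve. De Jong and Oort [dJO] extended it to positive characteristic, and Voisin [V] and Martin [Ma] extended it to curves of bounded gonality. No gonality bound can imply Theorem 1.3, because abelian covers of $\mathbb P^1$ have unbounded gonality, as the Fermat curves show.

**Remark 1.4.** We do not settle the original question over number fields, or the question over finitely generated fields of Kronecker dimension at most three. Remark 3.6 explains where the method stops. The varieties in Theorem 1.1 are isotrivial over $k$.

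### 1.2 Abelian covers and tropical subtori

Our starting point is an idea of Sheridan and Smith [SS, §3.5 and §5]. A curve in a non-Archimedean torus tropicalizes to a tropical curve in a real torus $B(M)=\mathbb R^g/M\mathbb Z^g$, and rational independence among the entries of $M$ restricts such curves severely. They show that a torus whose dual is simple and has no polarization contains no tropical curve, and they use this to obstruct Lagrangian cobordisms.

Our tori are polarized, so they contain many curves, and we need a quantitative form of the idea. To each subspace $N\subset\mathbb C^g$ we attach a *defect*, which vanishes for the tangent space of a subtorus. We call $B(M)$ *$d$-simple* if subspaces in a suitable range of dimensions have defect greater than $d$. The argument then has three steps.

- The skeleton of a Galois cover of $\mathbb P^1$ is a graph lying over a tree. If the cover is abelian, we project the slopes of a tropical curve to a single character. All sheets over an edge then carry proportional slopes, however many sheets there are.
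- The slopes over any branch of the tree span a subspace of defect at most one, or at most $d$ for a $d$-abelian curve.
- Some union of branches spans a subspace whose dimension lies in the forbidden range.

The last step is the usual search for a balanced separator in a tree; see [DG] for the related link between treewidth and gonality. The notion of $d$-simplicity is a weak form of dimension expansion [LZ]. It can be achieved with only three independent periods, which is why small constant fields suffice. Multi-parameter degenerations governed by graphs are also used in [EGS], for a different problem.

### 1.3 Uniformization by radicals

Zariski [Z] proved that a generic complex curve of genus at least seven admits no map to $\mathbb P^1$ with solvable monodromy. He conjectured that it is not even dominated by a solvable cover of $\mathbb P^1$, that is, it has no parametrization by radicals. Pirola and Schlesinger [PS] showed that these two conditions on a curve are different.

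The function field of an abelian cover of $\mathbb P^1_{\mathbb C}$ has the form $\mathbb C(t,f_1^{1/n_1},\dots,f_m^{1/n_m})$ with $f_i\in\mathbb C(t)$. Theorem 1.3 therefore proves Zariski's conjecture for unnested radicals.

**Corollary 1.5** (see Corollary 4.5). *A generic curve of genus $g\ge3$ is not dominated by any abelian cover of $\mathbb P^1$.*

The bound is sharp, since curves of genus at most two are double covers of the line. In large genus, Theorem 1.3 also excludes any tower of radicals whose part below the last layer has degree at most $d$. We do not prove the conjecture for arbitrary towers.

## 2. Preliminaries

### 2.1 Abelian covers

Curves over an algebraically closed field are smooth, projective and connected.

**Definition 2.1.** An abelian variety $A$ over an algebraically closed field $k$ has *property $(N_d)$* if every morphism from a $d$-abelian curve to $A$ is constant.

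Equivalently, $A(L^{\mathrm{ab}})=A(k)$ for every extension $L/k(t)$ of degree at most $d$. Since $k$ is perfect, a map of minimal degree from a curve to $\mathbb P^1$ is separable.

Property $(N_d)$ is unaffected by an extension $k\subset k'$ of algebraically closed fields. Indeed, a counterexample over $k'$ is defined over a finitely generated $k$-algebra, and specializes to a counterexample at a general $k$-point.

A curve of genus $g\geq2$, or a principally polarized abelian variety, is *generic* if its moduli point is the generic point of the moduli space over the prime field. Equivalently, every algebraically closed field of definition has transcendence degree at least $3g-3$, respectively $g(g+1)/2$. A very general complex curve or principally polarized abelian variety is generic. The moduli spaces are irreducible [DM, FC], so it suffices to verify $(N_d)$ for one generic object in each characteristic.

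### 2.2 Totally degenerate abelian varieties

Let $\Omega$ be an algebraically closed field, complete for a non-trivial valuation $\operatorname{val}:\Omega^*\to\mathbb R$. Analytifications are Berkovich spaces. Throughout, $M$ is a real symmetric positive-definite $g\times g$ matrix.

An abelian variety $A$ over $\Omega$ has *tropical period matrix $M$* if
$$A^{\mathrm{an}}\cong(\mathbb G_m^g)^{\mathrm{an}}/\Lambda,$$
where $\operatorname{val}$ maps $\Lambda$ isomorphically onto $M\mathbb Z^g$. Taking valuations of coordinates then gives a continuous map
$$\operatorname{trop}:A^{\mathrm{an}}\to B(M)=\mathbb R^g/M\mathbb Z^g.$$
If $q$ is a symmetric matrix over $\Omega^*$ with $\operatorname{val}(q)=M$, the quotient by the lattice generated by its columns is a principally polarized abelian variety with tropical period matrix $M$ [FvdP, Chapter 6], [BL].

We also need such varieties over fields that are not complete.

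**Lemma 2.2.** *For each $g$ there is a non-empty open cone $\sigma$ of positive-definite symmetric matrices with the following property. Let $k$ be an algebraically closed field with a non-trivial real valuation, and let $M\in\sigma$ have entries in $\operatorname{val}(k^*)$. Then some abelian variety over $k$ has tropical period matrix $M$ over the completion of $k$.*

*Proof.* Put $D=g(g+1)/2$. We use a smooth toroidal compactification $\overline{\mathcal A}_g$ over $\mathbb Z$, for which [FC, Theorem IV.5.7] gives the following.

- The boundary is a relative normal crossing divisor, and the universal abelian scheme extends to a semi-abelian scheme.
- A maximal cone of the chosen decomposition, with generators $\sigma_1,\dots,\sigma_D$, corresponds to a stratum where $D$ boundary branches meet.
- Along this stratum there are formal coordinates $q_1,\dots,q_D$ defining those branches, and the family is Mumford's quotient of $\mathbb G_m^g$ by the periods $\prod_j q_j^{(\sigma_j)_{ab}}$.

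Let $\sigma$ be the interior of such a cone. The group $\operatorname{val}(k^*)$ is divisible, so $M=\sum_j a_j\sigma_j$ with positive $a_j\in\operatorname{val}(k^*)$. Choose $\pi_j\in k$ of valuation $a_j$.

Let $c$ be a point of the stratum over the residue field of $k$. On an étale neighbourhood $U$ of $c$, choose equations $z_j$ for the branches. Then $z:U\to\mathbb A^D_{\mathbb Z}$ is étale at $c$, and $z_j/q_j$ is a unit in the completed local ring. The valuation ring $k^\circ$ is henselian, so $(\pi_j)$ lifts to a point of $U(k^\circ)$ reducing to $c$.

The generic fibre of the resulting semi-abelian scheme is an abelian variety over $k$. Over the completion of $k$, Mumford's quotient is the analytic quotient [BL, §1]. Since $\operatorname{val}(q_j)=a_j$, its tropical period matrix is $M$. ∎

### 2.3 Skeleta

A *skeleton* of a curve $C$ over $\Omega$ is the metric dual graph $G\subset C^{\mathrm{an}}$ of a semistable model. The space $C^{\mathrm{an}}$ deformation retracts onto $G$, and $C^{\mathrm{an}}\setminus G$ is a disjoint union of open discs [BPR]. Skeleta of $\mathbb P^1$ are trees. We use three facts.

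**(S1)** If $f:C\to C'$ is finite, then $C'$ has a skeleton whose preimage is a skeleton of $C$. For suitable vertex sets, $f$ maps vertices to vertices and maps each edge homeomorphically onto an edge [ABBR, Theorem A].

**(S2)** Let $\Delta$ be a connected trivalent graph of genus $g$ with edge lengths $t_e\in\operatorname{val}(\Omega^*)$. It is the dual graph of the stable model of a curve of genus $g$ [ABBR, §3]. The Jacobian of this curve has tropical period matrix $\sum_e t_ex_ex_e^T$, where $x_e\in\mathbb Z^g$ is the functional on $H_1(\Delta;\mathbb Z)\cong\mathbb Z^g$ giving the coefficient of $e$ [BR].

**(S3)** If a curve of genus at least two is defined over an algebraically closed subfield $k\subset\Omega$, then so is its stable model. The edges of the corresponding skeleton therefore have lengths in $\operatorname{val}(k^*)$.

## 3. Tropical curves

### 3.1 Almost subtori

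A $\mathbb Q$-linear map $\epsilon:\mathbb R\to\mathbb R$ can be applied to $M$ entry by entry. Let $T(M)$ be the complex span of all the matrices $\epsilon(M)$. If $M=\sum_a t_aM_a$, with rational matrices $M_a$ and rationally independent real numbers $t_a$, then $T(M)$ is spanned by the $M_a$.

For a subspace $N\subset\mathbb C^g$, put
$$P(N)=\{n\in\mathbb C^g:\ T(M)\,n\subset N\},\qquad \delta(N)=\dim N-\dim P(N).$$
We call $\delta(N)$ the *defect* of $N$. It is non-negative, since $M\in T(M)$ is invertible. The complexified tangent space of a tropical subtorus of $B(M)$ has defect zero.

**Definition 3.1.** The torus $B(M)$ is *$d$-simple* if there is an integer $s\ge d$ such that

- (a) $\delta(N)>0$ whenever $0<\dim N\le s$;
- (b) $\delta(N)>d$ whenever $s<\dim N\le 2s$.

**Lemma 3.2.** *If $\dim T(M)n>2d$ for every non-zero $n\in\mathbb C^g$, then $B(M)$ is $d$-simple.*

*Proof.* If $\dim N\le2d$ then $P(N)=0$, so $\delta(N)=\dim N$. Take $s=d$. ∎

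### 3.2 Existence results for $d$-simple tori

Following [SS], call $M$ *irrational symmetric* if its entries $M_{ab}$, $a\le b$, are rationally independent.

**Lemma 3.3.** *If $M$ is irrational symmetric and $g>2d$, then $B(M)$ is $d$-simple.*

*Proof.* Here $T(M)$ consists of all symmetric matrices, so $T(M)n=\mathbb C^g$ for $n\ne0$. Apply Lemma 3.2. ∎

**Lemma 3.4.** *Let $\Delta$ be a $3$-edge-connected graph of genus $g\geq 1$ and girth at least $4d-1$, with rationally independent edge lengths $t_e>0$. If $M=\sum_et_ex_ex_e^T$, then $B(M)$ is $d$-simple.*

*Proof.* Let $n\in H_1(\Delta;\mathbb C)$ be non-zero. Then $T(M)n$ is spanned by the $x_e$ with $e$ in the support of $n$. This support contains an embedded cycle $Z$ with $m\ge4d-1$ edges.

Suppose that deleting the edges of $Z$ leaves $c$ components. A linear relation among the $x_e$, $e\in Z$, is a cochain supported on $Z$ that vanishes on all cycles. It is thus the coboundary of a function constant on each of the $c$ components. So the relations form a space of dimension $c-1$.

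Each component contains a vertex of $Z$. It cannot contain exactly one, since the two edges of $Z$ at that vertex would then disconnect $\Delta$. Hence $c\le m/2$, and
$$\dim T(M)n\ge m-c+1\ge m/2+1>2d.$$
Apply Lemma 3.2. ∎

These examples have many independent periods. In fact three are enough.

**Proposition 3.5.** *Let $g>14d$. There is a non-empty Zariski-open set $\mathcal U$ of triples of complex symmetric matrices such that $B(M)$ is $d$-simple whenever $T(M)$ is spanned by a triple in $\mathcal U$.*

*Proof.* Take $s=5d$. If (a) or (b) fails, there are subspaces $P$ and $N$ with $M_aP\subset N$ for $a=1,2,3$ and $\dim P=\dim N-e$, where either

- $e=0$ and $1\le\dim N\le5d$; or
- $e=d$ and $5d<\dim N\le10d$.

Let $R$ be the annihilator of $N$ for the standard bilinear form. Put $p=\dim P$, $q=\dim R$ and $i=\dim(P\cap R)$. Then $p+q=g-e$, and in both cases $p,q>4e$.

The pairs $(P,R)$ with given $p,q,i$ form a variety of dimension at most
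$$i(g-i)+(p-i)(g-p)+(q-i)(g-q)=2pq+e(p+q)-i(e+i).$$
The map $R\otimes P\to\operatorname{Sym}^2\mathbb C^g$ has kernel $\bigwedge^2(P\cap R)$. So for a fixed pair, the equations $R^TM_aP=0$ impose $3\left(pq-\binom i2\right)$ independent linear conditions on the triple. The number of conditions exceeds the number of parameters by at least
$$pq-e(p+q)-\tfrac12i^2+\tfrac32 i+ie\ \ge\ \tfrac12pq-e(p+q)\ >\ 0,$$
where we used $i^2\le pq$ and $p,q>4e$.

There are finitely many choices of $e,p,q,i$. The triples for which (a) or (b) fails therefore lie in a proper closed subset. ∎

**Remark 3.6.** If $\dim T(M)\le2$, the members of $T(M)$ can be diagonalized simultaneously by a congruence, because $M$ is positive definite. There is then a line of defect zero, and $B(M)$ is not $1$-simple. So three periods are necessary for our method.

### 3.3 Flows

Let $G$ be a finite connected graph with oriented edges, edge set $E$, and lengths $\ell_e>0$. For $v=(v_e)\in(\mathbb C^g)^E$, a subset $L\subset E$ and a vertex $x$, put
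$$w_x^L(v)=\sum_{e\in L,\ \mathrm{head}(e)=x}v_e\ -\sum_{e\in L,\ \mathrm{tail}(e)=x}v_e.$$

**Definition 3.7.** We call $v$ a *flow* for $M$ if $w^E_x(v)=0$ for every vertex $x$, and there is a linear map $n_v:H_1(G;\mathbb C)\to\mathbb C^g$ such that
$$\sum_{e}z_e\,\epsilon(\ell_e)\,v_e=\epsilon(M)\,n_v(z)\tag{1}$$
for every cycle $z=\sum z_e e$ and every $\mathbb Q$-linear map $\epsilon:\mathbb R\to\mathbb R$.

Flows form a complex vector space. An automorphism $\gamma$ of $G$ preserving lengths and orientations acts on this space by $(\gamma v)_e=v_{\gamma^{-1}e}$.

**Example 3.8.** A *parametrized tropical curve* is a continuous map $G\to B(M)$ that is affine on each edge $e$, with slope $v_e\in\mathbb Z^g$, and is balanced: $w_x^E(v)=0$ for all $x$. Its slopes form a flow. Indeed, the displacement along an integral cycle $z$ is a period, so
$$\sum_e z_e\ell_ev_e=Mn_v(z)\quad\text{with } n_v(z)\in\mathbb Z^g.$$
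Applying $\epsilon$ and extending linearly in $z$ gives (1).

Let a finite group $\Gamma$ act on $G$, preserving lengths and orientations. Let $W$ be a $\Gamma$-stable space of flows with $\dim W\le d$. For $L\subset E$, put
$$N_L=\operatorname{span}\{v_e:\ v\in W,\ e\in L\}\subset\mathbb C^g,$$
and let $\partial L$ be the set of vertices incident both to $L$ and to $E\setminus L$.

**Lemma 3.9.** *Let $L\subset E$ be $\Gamma$-stable. If $\partial L$ lies in a single $\Gamma$-orbit, then $\delta(N_L)\le d$. If $\partial L$ is empty, then $\delta(N_L)=0$.*

*Proof.* Let $F\subset\mathbb C^g$ be the span of the vectors $w^L_x(v)$, for all vertices $x$ and all $v\in W$. Balancing shows that $w_x^L(v)=0$ for $x\notin\partial L$. We also have $w^L_{\gamma x}(v)=w^L_x(\gamma^{-1}v)$. So either $\partial L$ is empty and $F=0$, or $F$ is the image of the single linear map $w_x^L:W\to\mathbb C^g$ for any $x\in\partial L$. It therefore suffices to prove that $\delta(N_L)\le\dim F$.

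Let $U$ be the orthogonal complement of $F$ for the standard Hermitian form, and write $^*$ for the conjugate transpose. Choose a basis $(v^i)$ of $W$. For $u\in U$, the chain
$$z_i(u)=\sum_{e\in L}\big((v_e^i)^*u\big)\,e$$
is a cycle, since its boundary has coefficient $w^L_x(v^i)^*u=0$ at $x$. Define
$$\varphi(u)=\sum_i n_{v^i}\big(z_i(u)\big),\qquad X_\epsilon=\sum_i\sum_{e\in L}\epsilon(\ell_e)\,v^i_e\,(v^i_e)^*.$$
The map $\varphi:U\to\mathbb C^g$ is linear and independent of $\epsilon$. Applying (1) to the flow $v^i$ and the cycle $z_i(u)$, and summing over $i$, gives
$$X_\epsilon\,u=\epsilon(M)\,\varphi(u)\qquad(u\in U).\tag{2}$$
The image of $X_\epsilon$ lies in $N_L$ for every $\epsilon$. Hence $\varphi(U)\subset P(N_L)$.

Now take $\epsilon=\mathrm{id}$. The lengths are positive, so $X_{\mathrm{id}}$ is positive semi-definite with kernel $N_L^\perp$, and its rank is $\dim N_L$. Since $M$ is invertible, (2) gives
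$$\dim P(N_L)\ge\dim\varphi(U)=\dim X_{\mathrm{id}}U\ge\dim N_L-\dim F.\qquad∎$$

### 3.4 Non-existence results for flows

**Proposition 3.10.** *Suppose that $B(M)$ is $d$-simple and that the quotient graph $G/\Gamma$ is a tree. Then every $\Gamma$-stable space $W$ of flows with $\dim W\le d$ is zero.*

*Proof.* Suppose $W\ne0$, and let $s\geq d$ be as in Definition 3.1. Write $\nu(L)=\dim N_L$. This function is subadditive on unions. If $L$ is a single orbit of edges then $\nu(L)\le d$, because $v_{\gamma e}=(\gamma^{-1}v)_e$.

We have $N_E\ne0$, and $\delta(N_E)=0$ by Lemma 3.9. Condition (a) gives $\nu(E)>s$.

Root the tree. For each of its vertices $y$, let $L_y$ be the set of edges of $G$ lying over the subtree formed by $y$ and its descendants. Choose $y$ as far from the root as possible subject to $\nu(L_y)>s$, and let $y_1,\dots,y_m$ be its children. Let $L_j$ be the union of $L_{y_j}$ with the orbit of edges over $yy_j$. Then
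$$L_y=L_1\cup\dots\cup L_m,\qquad \nu(L_j)\le s+d\le2s.$$

If some $\nu(L_j)>s$, put $L=L_j$. Otherwise, let $L$ be the first of the unions $L_1\cup\dots\cup L_j$ on which $\nu$ exceeds $s$. In both cases
$$s<\nu(L)\le2s,$$
the set $L$ is $\Gamma$-stable, and $\partial L$ lies in the orbit of vertices over $y$. Lemma 3.9 gives $\delta(N_L)\le d$, contradicting (b). ∎

## 4. From covers to tropical curves

### 4.1 Tropicalization

Let $A$ be an abelian variety over $\Omega$ with tropical period matrix $M$. The following lemma is standard (compare [BR]); we recall the argument.

**Lemma 4.1.** *Let $h:C\to A$ be a non-constant morphism from a curve, and let $G$ be a skeleton of $C$. Then $\operatorname{trop}\circ\, h$ restricts to a parametrized tropical curve $G\to B(M)$, and the associated flow is non-zero.*

*Proof.* After subdividing, we may assume that $G$ has no loop edges. For a vertex $x$, let $U_x\subset C^{\mathrm{an}}$ be the preimage of the open star of $x$ under the retraction. This set is simply connected. The map $(\mathbb G_m^g)^{\mathrm{an}}\to A^{\mathrm{an}}$ is a topological covering and a local isomorphism, so $h|_{U_x}$ lifts to a $g$-tuple of invertible analytic functions.

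For such a function $u$, the valuation $\operatorname{val}(u)$ is constant on each open disc and is affine with integer slope along each edge. Its outgoing slopes at $x$ are the orders of a non-zero rational function on the residue curve at $x$, so they sum to zero [BPR, §§2, 5]. Thus $\operatorname{trop}\circ\, h$ factors through the retraction, and is a parametrized tropical curve on $G$.

If all the slopes vanish, then $h(C^{\mathrm{an}})$ lies in one fibre of $\operatorname{trop}$. The covering is trivial over a neighbourhood of this fibre, so $h$ lifts to a map $C^{\mathrm{an}}\to(\mathbb G_m^g)^{\mathrm{an}}$. Since $C$ is proper, this lift is constant, a contradiction. ∎

### 4.2 Galois covers

**Theorem 4.2.** *If $A$ has tropical period matrix $M$ and $B(M)$ is $d$-simple, then $A$ has property $(N_d)$.*

*Proof.* Let $C_0\to X$ be an abelian cover, let $X\to\mathbb P^1$ be separable of degree at most $d$, and suppose that $C_0\to A$ is non-constant. Let $f:C\to\mathbb P^1$ be the Galois closure of $C_0\to\mathbb P^1$. Write $\Gamma$ for its group and $H\subset\Gamma$ for the subgroup corresponding to $X$. Then $[\Gamma:H]\le d$, and the composite $h:C\to A$ is non-constant and invariant under the commutator subgroup $[H,H]$.

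By (S1), there is a skeleton $\mathcal T$ of $\mathbb P^1$ such that $G=f^{-1}(\mathcal T)$ is a skeleton of $C$. Choose vertex sets as in (S1), and orient the edges of $G$ by pulling back an orientation of the tree $\mathcal T$. The group $\Gamma$ acts on $G$, preserving lengths and orientations. It acts transitively on the fibres of $f^{\mathrm{an}}$, because the extensions of a valuation to a Galois extension are conjugate. Hence $G/\Gamma=\mathcal T$.

Let $v\ne0$ be the flow of $h$ given by Lemma 4.1. It is fixed by $[H,H]$, so $H$ acts on the complex span of $Hv$ through an abelian quotient. This span therefore contains a simultaneous eigenvector $v'\ne0$ for $H$. The span $W$ of $\Gamma v'$ is a non-zero $\Gamma$-stable space of flows, and
$$\dim W\le[\Gamma:H]\le d.$$
This contradicts Proposition 3.10. ∎

### 4.3 Consequences for abelian varieties

**Corollary 4.3.** *Over any algebraically closed field $k$ of Kronecker dimension at least $3$, there is an abelian variety of dimension $g=14d+1$ with property $(N_d)$.*

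*Proof.* By Section 2.1, we may take $k$ to be the algebraic closure of $\mathbb Q(x,y)$ or of $\mathbb F_p(x,y,z)$. In the first case, give a prime number and $x,y$ the valuations $1,\sqrt2,\sqrt3$. In the second, give these valuations to $x,y,z$. This defines a monomial valuation, which we extend to $k$.

The rational points of the open cone $\sigma$ of Lemma 2.2 are Zariski dense in the space of symmetric matrices. We can therefore choose rational matrices $M_1,M_2,M_3\in\sigma$ forming a triple in the set $\mathcal U$ of Proposition 3.5. Put
$$M=M_1+\sqrt2\,M_2+\sqrt3\,M_3.$$
Then $M\in\sigma$, its entries lie in $\operatorname{val}(k^*)$, and $B(M)$ is $d$-simple. Lemma 2.2 provides an abelian variety over $k$ with this tropical period matrix. By Theorem 4.2 it has property $(N_d)$ over the completion of $k$, and hence over $k$. ∎

For the next two results, let $\Omega$ be the field of Hahn series with real exponents over the algebraic closure of the prime field. It is complete and algebraically closed. The valuation is trivial on the prime field, so elements with rationally independent valuations are algebraically independent.

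**Corollary 4.4.** *A generic principally polarized abelian variety of dimension $g>2d$ has property $(N_d)$.*

*Proof.* Choose $M$ irrational symmetric, and a principally polarized $A$ over $\Omega$ with tropical period matrix $M$. It has property $(N_d)$ by Lemma 3.3 and Theorem 4.2. We must check that it is generic.

Suppose that $A$ is defined over an algebraically closed subfield $k$. Choose a curve $C\subset A$ of genus at least two defined over $k$, for example an intersection of hyperplane sections. By (S3), $C$ has a skeleton whose lengths $\ell_e$ lie in $\operatorname{val}(k^*)$. Let $v$ be the flow of the inclusion.

Apply Lemma 3.9 with $\Gamma$ trivial, $W=\mathbb Cv$ and $L=E$. The slopes $v_e$ span a non-zero subspace of defect zero. As $T(M)n=\mathbb C^g$ for all $n\neq0$, this subspace is $\mathbb C^g$. Hence $\sum_e\ell_ev_ev_e^T$ is invertible.

Each coordinate of $v$ is an integral cycle, so Example 3.8 gives
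$$\sum_e\ell_ev_ev_e^T=MR$$
for an integer matrix $R$, which must be non-singular. The entries of $M$ therefore lie in $\operatorname{val}(k^*)$, and $k$ has transcendence degree at least $g(g+1)/2$. ∎

**Corollary 4.5.** *The Jacobian of a generic curve $Y$ of genus $g$ has property $(N_1)$ if $g\ge3$, and property $(N_d)$ if $g$ is sufficiently large in terms of $d$. In these cases $Y$ is not dominated by a $1$-abelian, respectively $d$-abelian, curve.*

*Proof.* Choose a trivalent $3$-edge-connected graph $\Delta$ of genus $g$ and girth at least $4d-1$. For $d=1$, take $K_4$ if $g=3$ and the prism over a $(g-1)$-gon if $g\ge4$. For general $d$, such graphs exist for all large $g$: a random cubic graph is asymptotically almost surely $3$-connected, and has girth at least $4d-1$ with probability bounded away from zero [W, §2].

Give the $3g-3$ edges rationally independent lengths, and let $Y$ be a curve over $\Omega$ as in (S2). By (S3), it is generic. Its Jacobian has property $(N_d)$ by Lemma 3.4 and Theorem 4.2. Finally, a dominant map from a curve to $Y$ gives a non-constant map to the Jacobian. ∎

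## 5. From covers to Mordell–Weil groups

### 5.1 Twisting

An abelian variety with property $(N_d)$ acquires no new points over $k(t)^{\mathrm{ab}}$, but it retains its constant points. We remove all but finitely many of these by a non-abelian twist; see [MRS] for this construction in general.

**Proposition 5.1.** *Let $k$ be algebraically closed of Kronecker dimension at least $3$, and put $F=k(t)$. There is a non-zero abelian variety $\mathcal A$ over $F$ such that $\mathcal A(L^{\mathrm{ab}})$ is finite whenever $[L:F]\le d$.*

*Proof.* Put $n=\max(5,d+1)$. By Corollary 4.3, there is a non-zero abelian variety $A$ over $k$ with property $(N_{nd})$.

Choose a Galois extension $\widetilde F/F$ with group $S_n$. One is obtained by restricting the cover $\mathbb A^n\to\mathbb A^n/S_n\cong\mathbb A^n$ to a general line, whose preimage is irreducible by Bertini's theorem [J, Théorème 6.3]. Let $F_i\subset \widetilde F$ be the fixed field of the stabilizer of $i$, so that $[F_i:F]=n$.

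The group $S_n$ acts on
$$\Big\{(a_1,\dots,a_n)\in A^n:\ \sum a_i=0\Big\}\cong A^{n-1}.$$
Let $\mathcal A$ be the twist of this abelian variety by $\widetilde F/F$. For an algebraic extension $F'/F$, a point of $\mathcal A(F')$ is a tuple $(a_i)\in A(\widetilde FF')^n$ satisfying
$$\sum a_i=0,\qquad \gamma(a_i)=a_{\gamma(i)}\quad\text{for all }\gamma\in\operatorname{Gal}(\widetilde FF'/F').\tag{3}$$
In particular $a_i\in A(F_iF')$.

Take $F'=L^{\mathrm{ab}}$ with $[L:F]\le d$. The field $F_iL^{\mathrm{ab}}$ is abelian over $F_iL$, and $[F_iL:F]\le nd$. Property $(N_{nd})$ shows that each $a_i$ lies in $A(k)$. So (3) gives $a_i=a_{\gamma(i)}$ for all $\gamma\in\operatorname{Gal}(\widetilde FL^{\mathrm{ab}}/L^{\mathrm{ab}})$.

The subgroup $\operatorname{Gal}(\widetilde FL/L)\subset S_n$ has index at most $d<n$. As $n\ge5$, it contains the alternating group, and so does its commutator subgroup $\operatorname{Gal}(\widetilde FL^{\mathrm{ab}}/L^{\mathrm{ab}})$. The $a_i$ are therefore all equal, and their common value is killed by $n$. Thus
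$$\mathcal A(L^{\mathrm{ab}})\cong A(k)[n],$$
which is finite. ∎

### 5.2 Descent

**Theorem 5.2.** *Let $k$ be any field of Kronecker dimension at least $3$, and let $d\geq 1$. There is a non-zero abelian variety $\mathcal A$ over $k(t)$ such that $\mathcal A(L^{\mathrm{ab}})$ is finite whenever $[L:k(t)]\le d$.*

*Proof.* Let $\mathcal A_1$ be an abelian variety over $\bar k(t)$ given by Proposition 5.1. An automorphism of $\bar k$ extends to $\bar k(t)$ by fixing $t$, and then to an algebraic closure. There it permutes the extensions of degree at most $d$ and their maximal abelian extensions. So every conjugate of $\mathcal A_1$ by an automorphism of $\bar k$ also satisfies the conclusion of Proposition 5.1.

The variety $\mathcal A_1$ is defined over $k'(t)$ for some finite extension $k'/k$. In positive characteristic, conjugating by a power of the Frobenius automorphism of $\bar k$ lets us assume that $k'/k$ is separable. Let $\mathcal A$ be the Weil restriction of $\mathcal A_1$ from $k'(t)$ to $k(t)$. It is an abelian variety, and over $\bar k(t)$ it is a finite product of conjugates of $\mathcal A_1$.

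If $[L:k(t)]\le d$, then $[L\bar k:\bar k(t)]\le d$ and $L^{\mathrm{ab}}\subset(L\bar k)^{\mathrm{ab}}$. Hence $\mathcal A(L^{\mathrm{ab}})$ is contained in a finite product of finite groups. ∎

### 5.3 Conclusions

**Corollary 5.3.** *Let $K$ be a finitely generated transcendental extension of a field $k$ of Kronecker dimension at least $3$. Then there is a non-zero abelian variety $\mathcal A$ over $K$ with $\mathcal A(K^{\mathrm{ab}})$ finite, and $K^{\mathrm{ab}}$ is not large.*

*Proof.* Adjoining to $k$ all but one element of a transcendence basis, we may assume that $K$ is a finite extension of $k(t)$. Apply Theorem 5.2 with $d=[K:k(t)]$, and extend scalars to $K$.

The origin of $\mathcal A$ is a smooth rational point. Setting all but one member of a regular system of parameters equal to zero defines, near the origin, a smooth curve through it. This curve has a $K^{\mathrm{ab}}$-point, and has only finitely many. So $K^{\mathrm{ab}}$ is not large. ∎

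## References

[ABBR] O. Amini, M. Baker, E. Brugallé, J. Rabinoff, *Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta*, Res. Math. Sci. 2 (2015); arXiv:1303.4812.

[BF] L. Bary-Soroker, A. Fehm, *Open problems in the theory of ample fields*, Sémin. Congr. 27 (2013).

[BL] S. Bosch, W. Lütkebohmert, *Degenerating abelian varieties*, Topology 30 (1991).

[BPR] M. Baker, S. Payne, J. Rabinoff, *On the structure of non-Archimedean analytic curves*, Contemp. Math. 605 (2013).

[BR] M. Baker, J. Rabinoff, *The skeleton of the Jacobian, the Jacobian of the skeleton, and lifting meromorphic functions from tropical to algebraic curves*, Int. Math. Res. Not. (2015).

[DG] J. van Dobben de Bruyn, D. Gijswijt, *Treewidth is a lower bound on graph gonality*, Algebr. Comb. 3 (2020).

[dJO] A. J. de Jong, F. Oort, *Hyperelliptic curves in abelian varieties*, J. Math. Sci. 82 (1996).

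[DM] P. Deligne, D. Mumford, *The irreducibility of the space of curves of given genus*, Publ. Math. IHÉS 36 (1969).

[EGS] P. Engel, O. de Gaay Fortman, S. Schreieder, *Matroids and the integral Hodge conjecture for abelian varieties*, arXiv:2507.15704.

[FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.

[FJ] G. Frey, M. Jarden, *Approximation theory and the rank of abelian varieties over large algebraic fields*, Proc. London Math. Soc. 28 (1974).

[FP] A. Fehm, S. Petersen, *On the rank of abelian varieties over ample fields*, Int. J. Number Theory 6 (2010).

[FvdP] J. Fresnel, M. van der Put, *Rigid Analytic Geometry and Its Applications*, Birkhäuser, 2004.

[IL] B.-H. Im, M. Larsen, *Infinite rank of elliptic curves over $\mathbb Q^{\mathrm{ab}}$*, Acta Arith. 158 (2013).

[J] J.-P. Jouanolou, *Théorèmes de Bertini et applications*, Birkhäuser, 1983.

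[LZ] A. Lubotzky, E. Zelmanov, *Dimension expanders*, J. Algebra 319 (2008).

[Ma] O. Martin, *On a conjecture of Voisin on the gonality of very general abelian varieties*, Adv. Math. 369 (2020); arXiv:1902.01311.

[MRS] B. Mazur, K. Rubin, A. Silverberg, *Twisting commutative algebraic groups*, J. Algebra 314 (2007).

[Pe] S. Petersen, *On a question of Frey and Jarden about the rank of abelian varieties*, J. Number Theory 120 (2006).

[Pi] G. P. Pirola, *Curves on generic Kummer varieties*, Duke Math. J. 59 (1989).

[Po] F. Pop, *Embedding problems over large fields*, Ann. of Math. 144 (1996).

[PS] G. P. Pirola, E. Schlesinger, *A curve algebraically but not rationally uniformized by radicals*, J. Algebra 289 (2005).

[RW] M. Rosen, S. Wong, *The rank of abelian varieties over infinite Galois extensions*, J. Number Theory 92 (2002).

[SS] N. Sheridan, I. Smith, *Lagrangian cobordism and tropical curves*, J. Reine Angew. Math. 774 (2021); arXiv:1805.07924.

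[V] C. Voisin, *Chow rings and gonality of general abelian varieties*, Ann. H. Lebesgue 1 (2018); arXiv:1802.07153.

[W] N. Wormald, *Models of random regular graphs*, in Surveys in Combinatorics, Cambridge University Press, 1999.

[Z] O. Zariski, *Sull'impossibilità di risolvere parametricamente per radicali un'equazione algebrica $f(x,y)=0$ di genere $p>6$ a moduli generali*, Atti Accad. Naz. Lincei Rend. (6) 3 (1926).
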